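# Counting Homomorphisms from Planar Graphs Modulo an Integer: No Dichotomy Unless P = UP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting homomorphisms to a fixed graph $H$ modulo a prime is either in polynomial time or complete for its class. This was conjectured by Faben and Jerrum for the modulus 2, established for trees and all primes by Göbel, Lagodzinski and Seidel, and proved in general by Bulatov and Kazeminia. Exact counting obeys a dichotomy as well, and Liu and Meng recently showed that it survives the restriction to planar inputs.

We show that the modular dichotomy does not survive this restriction, for any modulus. For every $k\ge2$ and every NP search problem with unique witnesses, there is a simple graph $H$ such that counting homomorphisms from planar graphs to $H$ modulo $k$ is polynomial-time equivalent to the search problem. One such graph gives a problem equivalent to integer factorisation. Unless $\mathsf P=\mathsf{UP}$, some graph gives a problem that is neither tractable nor $\#_k\mathsf P$-hard. Moreover, unless all of $\#_k\mathsf P$ is tractable, it is undecidable whether a given graph yields a tractable problem. As an intermediate result, we show that modulo $k$ a single simple graph can simulate any binary constraint language on planar instances.

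## 1 Introduction

The complexity of graph homomorphism problems is governed by dichotomy theorems. Hell and Nešetřil [11] proved one for deciding whether an input graph maps to a fixed graph $H$, and Dyer and Greenhill [5] proved one for counting such maps. By Ladner's theorem [13], no statement of this kind holds for all of $\mathsf{NP}$ unless $\mathsf P=\mathsf{NP}$. A dichotomy therefore says that homomorphism problems are too structured to imitate arbitrary computations.

Faben and Jerrum [6] began the study of these counts modulo 2. They observed that an automorphism of $H$ of prime order $p$ allows us to replace $H$ by its subgraph of fixed points without changing any count modulo $p$. Their conjecture says that no other cancellation matters. Göbel, Lagodzinski and Seidel [9] proved the corresponding statement for all primes when $H$ is a tree. They pointed out that the absence of problems of intermediate complexity is far from obvious, and they exhibited obstacles for composite moduli. Bulatov and Kazeminia [2] later proved the dichotomy for all primes and all graphs.

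Planar inputs are where counting problems have produced their most surprising algorithms. For exact counting they are now understood: Liu and Meng [14] show that every unweighted target that is hard on general graphs stays hard on planar graphs. We study the remaining combination, planar inputs and modular counting.

**Problem 1.1.**
*Name.* $\#_k\mathrm{PlanarHomsTo}H$.
*Parameter.* An integer $k\ge2$ and a simple graph $H$.
*Input.* A planar graph $G$.
*Output.* $|\mathrm{Hom}(G\to H)| \pmod k$.

Dropping either the planarity or, for prime $k$, the modulus gives a family with a dichotomy. Our main result shows that the two together give a family that can imitate every unambiguous computation. A polynomial-time verifier $V$ is *unambiguous* if it accepts at most one witness for each input, and $\mathrm{Search}(V)$ is the problem of finding that witness.

**Theorem 1.2.** Let $k\ge2$ and let $V$ be an unambiguous verifier. There is a simple graph $H$ such that $\#_k\mathrm{PlanarHomsTo}H$ and $\mathrm{Search}(V)$ are equivalent under polynomial-time Turing reductions.

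**Corollary 1.3.** Let $k\ge 2$.

1. There is a simple graph $H$ such that $\#_k\mathrm{PlanarHomsTo}H$ is equivalent to integer factorisation.
2. If $\mathsf P\ne\mathsf{UP}$, there is a simple graph $H$ such that $\#_k\mathrm{PlanarHomsTo}H$ is neither in $\mathsf{FP}$ nor $\#_k\mathsf P$-hard.

One might still hope for a criterion that recognises the tractable targets, as the order-$p$ reduced form does for general inputs. There is no effective one.

**Theorem 1.4.** Let $k\ge2$. From a Turing machine $M$ one can compute a simple graph $H_M$ such that $\#_k\mathrm{PlanarHomsTo}H_M$ is $\#_k\mathsf P$-complete if $M$ halts on the empty input, and is in $\mathsf{FP}$ otherwise. Hence, unless $\#_k\mathsf P\subseteq\mathsf{FP}$, both tractability and completeness are undecidable properties of $H$.

Both theorems rest on a simulation of planar constraint satisfaction by one unweighted, undirected, loopless graph. The problem $\#_k\mathrm{PlanarCSP}(\Gamma)$ is defined in Section 2.

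**Theorem 1.5.** Let $\Gamma$ be a finite binary constraint language, let $k\ge2$ and let $\Delta\ge1$. One can compute a simple graph $H$ such that

1. $\#_k\mathrm{PlanarHomsTo}H$ reduces to $\#_k\mathrm{PlanarCSP}(\Gamma)$;
2. $\#_k\mathrm{PlanarCSP}(\Gamma)$, on instances of maximum degree at most $\Delta$, reduces to $\#_k\mathrm{PlanarHomsTo}H$.

If $\Gamma$ contains equality on every sort, then each variable can be split into a path of equal copies. In that case $\Delta=3$ makes the two problems equivalent.

### 1.1 Modular and unambiguous counting

The class $\#_k\mathsf P$ consists of the functions in $\#\mathsf P$ taken modulo $k$. The class $\mathsf{UP}$ consists of the languages that have an unambiguous verifier. We have $\mathsf P=\mathsf{UP}$ exactly when every problem $\mathrm{Search}(V)$ is in $\mathsf{FP}$, since the bits of a unique witness form a language in $\mathsf{UP}$. The hypothesis $\mathsf P\neq\mathsf{UP}$ is equivalent to the existence of injective worst-case one-way functions [10]. It holds, for example, if factorisation is not in $\mathsf{FP}$.

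### 1.2 Related work

The steps towards the theorem of Bulatov and Kazeminia include square-free targets [8, 12] and $K_4$-minor-free targets modulo 2 [7]. These results restrict the target and allow arbitrary inputs. That the modulus matters on planar inputs was discovered by Valiant [16], who found a planar counting problem that is easy modulo 7 and hard modulo 2.

For exact planar counting, Cai, Maran and Young [3] proved that it is undecidable whether planar edge gadgets can separate two given colours. This was a barrier to a proof method only: the classification for nonnegative weights, due to Liu and Meng [14] and to Cai and Tang [4], is explicit.

Closest to our work is the recent preprint [17], which shows that tractability is undecidable for planar counting problems with more general constraints. Our problems have a single symmetric 0/1 constraint, the setting in which exact planar counting does have an explicit dichotomy. Our proofs do not use the results of these papers.

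Several of our tools are classical: inclusion–exclusion over neighbourhoods, the use of twin vertices as weights, Cook–Levin tableaux, and discharging. Using Euler's formula to find an undamaged copy of a computation in an arbitrary planar diagram is reminiscent of the hub arguments of combinatorial group theory [15].

### 1.3 Beyond cancellation by automorphisms

**Labels from shape.** An input graph carries no labels, so each of its vertices may try to play every role in $H$. Modulo $k$, twin vertices let us demand that a vertex *has* a neighbour in a given role. We demand an independent set $O$ such that every other vertex has four neighbours in $O$. A general graph may have many such sets, but a planar graph has at most one. Starting from $O$, every vertex can read a label off the shape of its surroundings. This proves Theorem 1.5.

**Rooms.** A computation can be written on a grid, but we must also solve inputs that only look like a grid locally, such as branched covers. We use a pattern that divides a sphere into millions of rectangular *rooms*. A discharging argument shows that every planar graph following this pattern contains at least one undamaged room.

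**Floods.** One undamaged room says nothing about the variables in the damaged ones. We therefore give each variable of the computation a whole sphere of its own, and make its value constant on that sphere. Every room of the sphere holds a copy of the entire computation. A single undamaged room then determines the variable. Thus every planar input has at most one solution that survives modulo $k$, and an oracle for $\mathrm{Search}(V)$ finds it.

### 1.4 Limits

Our results concern planar inputs. They do not classify composite moduli on unrestricted inputs, the question raised in [9]. Also, Corollary 1.3(2) assumes $\mathsf P\ne\mathsf{UP}$, and we do not know whether the weaker assumption $\#_k\mathsf P\not\subseteq\mathsf{FP}$ suffices. We make no attempt to keep $H$ small.

### 1.5 Organisation

Section 2 fixes notation, and Section 3 proves Theorem 1.5. Section 4 contains the discharging argument. Section 5 encodes unambiguous computations in planar constraint systems. Section 6 derives Theorem 1.2 and Corollary 1.3, and Section 7 proves Theorem 1.4.

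## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$. Graphs are finite and simple, and $N(v)$ is the set of neighbours of $v$. Reductions are polynomial-time Turing reductions. The modulus $k\ge2$ is fixed throughout.

**Constraint languages.** A *binary constraint language* $\Gamma$ has finitely many *sorts* $s$, each with a finite domain $D_s$. It also has finitely many *edge labels*, each consisting of a tail sort $s$, a head sort $s'$ and a relation contained in $D_s\times D_{s'}$.

An *instance* is a graph with a sort on each vertex, and an orientation and a matching label on each edge. A *solution* gives each vertex a value from its domain so that all edge relations hold. We write $Z(I)$ for the number of solutions of $I$.

**Problem 2.1.**
*Name.* $\#_k\mathrm{PlanarCSP}(\Gamma)$.
*Parameter.* An integer $k\ge 2$ and a binary constraint language $\Gamma$.
*Input.* An instance $I$ whose graph is planar.
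*Output.* $Z(I)\pmod k$.

**Verifiers.** An *unambiguous verifier* is a deterministic polynomial-time Turing machine $V$ that takes two binary words $x,w$. For every $x$ it accepts at most one $w$, and the length of this *witness* is bounded by a polynomial in $|x|$.

**Problem 2.2.**
*Name.* $\mathrm{Search}(V)$.
*Parameter.* An unambiguous verifier $V$.
*Input.* A binary word $x$.
*Output.* The witness of $x$, or "none" if it has no witness.

**Planar graphs.** Every nonempty bipartite planar graph has a vertex of degree at most 3. For a connected plane graph, Euler's formula can be written as
$$\sum_v\bigl(4-\deg v\bigr)+\sum_F\bigl(4-|F|\bigr)=8, \tag{1}$$
where $|F|$ is the length of the boundary walk of the face $F$.

## 3 Simulating constraints by a single graph

We first show that homomorphism counts modulo $k$ can express any rule about the set of roles that a vertex sees among its neighbours.

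**Lemma 3.1.** Let $R$ be a finite set. For each $r\in R$ let $g_r:2^R\to\{0,1\}$ satisfy $g_r(S)=0$ whenever $r\in S$. One can compute a simple graph $H$ such that, for every graph $G$,
$$|\mathrm{Hom}(G\to H)|\equiv\sum_{\rho:V(G)\to R}\ \prod_{v\in V(G)} g_{\rho(v)}\bigl(\rho(N(v))\bigr)\pmod k .$$

*Proof.* For $r\in R$ and $X\subseteq R$, choose $c_{r,X}\in\{0,\dots,k-1\}$ congruent to $\sum_{S\supseteq X}(-1)^{|S\setminus X|}g_r(S)$. Möbius inversion gives
$$\sum_{X\supseteq S}c_{r,X}\equiv g_r(S)\pmod k.$$
The vertices of $H$ are the triples $(r,X,i)$ with $i\in[c_{r,X}]$. We join $(r,X,i)$ and $(r',X',i')$ if $r'\in X$ and $r\in X'$. Since $c_{r,X}=0$ whenever $r\in X$, there are no loops.

Fix the first coordinates $\rho$ of a map $V(G)\to V(H)$. The map is a homomorphism exactly when the set $X$ chosen at each vertex $v$ contains $\rho(N(v))$. These choices are independent, and their number at $v$ is $\sum_{X\supseteq\rho(N(v))}c_{\rho(v),X}$. ∎

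Call an independent set $O$ of a graph a *base* if every vertex outside $O$ has at least four neighbours in $O$.

**Lemma 3.2.** A planar graph $G$ has at most one base. In polynomial time one can find it or determine that there is none.

*Proof.* Start with $U=V(G)$. While $G[U]$ has a vertex of degree at most 3, select the first such vertex and remove it and its neighbours from $U$. We show that if $O$ is a base, the selected vertices form exactly $O$. This proves both claims, since the output can be tested.

Suppose the vertices selected so far form $O\setminus U$, as is the case initially. Their neighbours have been removed, so every vertex of $U\setminus O$ has four neighbours in $U\cap O$. The next selected vertex therefore lies in $O$. Its neighbours do not, so the invariant persists.

If $U\neq\emptyset$, the bipartite planar graph formed by the edges between $U\cap O$ and $U\setminus O$ has a vertex of degree at most 3. This vertex lies in $O$. As $O$ is independent, it has the same degree in $G[U]$. Hence the procedure stops only when $U=\emptyset$. ∎

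Now fix $\Gamma$ and $\Delta$. We move the edge labels to the vertices. A *tag* is a triple $(s,\chi,\tau)$, where $s$ is a sort, $\chi\in[\Delta^2+1]$ is a colour, and $\tau$ is a partial map from colours to pairs (edge label, "in" or "out").

Two tags $(s,\chi,\tau)$ and $(s',\chi',\tau')$ are *compatible* if $\chi\ne\chi'$ and the entries $\tau(\chi')$ and $\tau'(\chi)$ name the same label, with opposite orientations and matching sorts. A graph whose adjacent vertices have compatible tags determines an instance of $\Gamma$. Every instance of maximum degree at most $\Delta$ arises in this way: colour it greedily so that vertices at distance at most two get different colours.

We identify the tags with the elements of $J=\{6,8,\dots,L\}$ for a suitable even $L$. We write $D_j$ for the domain of the sort of tag $j$.

**Definition 3.3.** Let $O$ be a set of vertices of a graph $G$. Call its members *connectors* and the other vertices *nodes*. Two nodes are *linked* if they have a common connector neighbour.

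A node is a *seed* if it is adjacent to a node. It is *near* if it is not a seed but is linked to one. All other nodes are *far*. Each node gets a *class* as follows.

- Seeds have class 1.
- Near nodes that are not linked to a far node have class 2.
- Of the remaining near nodes, those linked to a node of class 2 have class 3, and the others have class 4.
- For $i=5,\dots,L$ in turn, a far node without a class gets class $i$ if one of its connector neighbours is adjacent both to a node of class $i-1$ and to a node of class $i-2$.
- All remaining nodes have class 0.

The *type* of a connector is the set of classes of its node neighbours. A *terminal* is a node of class $j\in J$ that is not linked to a node of class $j+1$. A *joint* is a connector whose neighbours are all terminals and whose type consists of two compatible tags.

All these notions can be computed in a fixed number of rounds. Initially a vertex knows only whether it lies in $O$. In each round it computes a new label from its own earlier labels and the set of lists of earlier labels of its neighbours. We add a last round in which every node notes the set of types of its connector neighbours. The list of all labels of a vertex is its *record*. There are finitely many possible records.

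We call $O$ *admissible* if it is independent, every node has connector neighbours of at least four different types, and adjacent vertices have different records. An admissible set is a base.

For admissible $O$ we define an instance $I(G,O)$ of $\Gamma$.

1. Keep only the terminals, the joints and the edges between them.
2. For each joint of type $\{j,j'\}$ with $j<j'$, contract its edges to terminals of class $j$.
3. Merge parallel edges.

The terminals in each contracted set have the same class, which we take as the tag of the set. Adjacent vertices then have compatible tags. Since the resulting graph is a minor of $G$, it is planar if $G$ is.

**Lemma 3.4.** One can compute a simple graph $H$ such that, for every graph $G$,
$$|\mathrm{Hom}(G\to H)|\equiv\sum_{O\text{ admissible}}Z(I(G,O))\pmod k.$$

*Proof.* A *role* is a record together with a value. The value lies in $D_j$ if the record describes a terminal of class $j$, or a joint of type $\{j,j'\}$ with $j<j'$. Otherwise it is a fixed dummy. Put $g_r(S)=1$ if a vertex of role $r$ whose neighbours have the set of roles $S$ passes the following tests, and $g_r(S)=0$ otherwise.

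1. Each round of its record follows correctly from the earlier rounds of its own and its neighbours' records.
2. The conditions for admissibility hold at the vertex.
3. If it is a joint of type $\{j,j'\}$ with $j<j'$, its value equals that of each neighbour of class $j$. Its value also stands in the relation given by the tags $j,j'$ to the value of each neighbour of class $j'$.

By the second test, $g_r(S)=0$ if $r\in S$. By induction on the rounds, the first test holds everywhere exactly when the records are those computed from the set $O$ they declare. So role assignments that pass all tests correspond bijectively to pairs consisting of an admissible set $O$ and a solution of $I(G,O)$. Apply Lemma 3.1. ∎

It remains to realise every tagged graph.

**Lemma 3.5.** Given a planar instance $I$ of maximum degree at most $\Delta$, one can construct in polynomial time a planar graph $G$ with an admissible set $O$ such that $I(G,O)\cong I$.

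*Proof.* For $j\ge5$, the *strip of length $j$* has nodes $x_1,\dots,x_j$. Consider the triples
$$T_3=\{x_1,x_2,x_3\},\qquad T_4=\{x_1,x_3,x_4\},\qquad T_i=\{x_{i-2},x_{i-1},x_i\}\quad(5\le i\le j).$$
For each nonempty set contained in some $T_i$, the strip has one connector, adjacent to exactly that set. The triples are the triangles of a triangulated polygon. Placing the connectors on its edges, inside its triangles and next to its corners gives a plane drawing with all nodes on the outer face.

For $j\in J$, the gadget $Q_j$ consists of a strip of length $j$, a strip of length 5 with nodes $x'_1,\dots,x'_5$, and the edge $x_1x_1'$. From the second strip we omit the connector adjacent only to $x_1'$.

Give $I$ compatible tags. Replace each vertex of tag $j$ by a copy of $Q_j$, with $x_j$ in the place of the vertex, and subdivide each edge of $I$ by a connector. The resulting graph $G$ is planar. Let $O$ be its set of connectors.

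In every strip, $x_1$ is the only seed and $x_2,x_3,x_4$ are the near nodes. The node $x_2$ is linked only within $T_3$. Both $x_3$ and $x_4$ are linked to the far node $x_5$, and of these two only $x_3$ is linked to $x_2$. Thus $x_i$ has class $i$ for $i\le4$.

By induction, $x_i$ has class $i$ for all $i$, through the connector of $T_i$. Indeed, $T_{i-1}$ and $T_i$ are the only triples containing both $x_{i-2}$ and $x_{i-1}$. A connector that subdivides an edge of $I$ has only two neighbours, so it never assigns a class.

Each node lies in a triple, whose four subsets containing that node give four types. The node $x_1'$ has lost one connector but lies in two triples, so it still sees five types. The only adjacent nodes are the pairs $x_1,x_1'$. Their records differ, because only $x_1$ sees the type $\{1\}$. Hence $O$ is admissible.

Since $J$ contains only even numbers greater than 5, the terminals are exactly the last nodes $x_j$ of the long strips. The joints are exactly the subdividing connectors. Therefore $I(G,O)\cong I$. ∎

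*Proof of Theorem 1.5.* Take $H$ from Lemma 3.4. For planar $G$, Lemma 3.2 shows that the sum in Lemma 3.4 has at most one term, and that we can find this term in polynomial time. This gives the first reduction. For the graph of Lemma 3.5 the single term is $Z(I)$, which gives the second. ∎

## 4 Rooms in planar skeletons

Put $m=2000$. A *position* is a pair $(z,\eta)$ with a *zone* $z\in\{0,\dots,4m\}$ and a residue $\eta\in\mathbb Z_6$. A zone is a *wall* if $z\equiv0\pmod4$, a *mark* if $z\equiv2\pmod4$, and *extreme* if $z\in\{0,4m\}$.

There is a *step* from $(z,\eta)$ to $(z',\eta+1)$ if $z'=z+1$, or $z'=z$ is odd, or $z'=z+2$ is even. A sequence of steps from one wall to the next may stay in the odd zones for any length of time, and it visits a mark exactly once.

**Definition 4.1.** The *pattern graph* $P$ has as vertices the triples $(\alpha_1,\alpha_2,h)$, where $\alpha_1,\alpha_2$ are positions and $h\in\mathbb Z_2$. Its edges are as follows.

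- For $i\in\{1,2\}$, an edge in *direction* $e_i$ changes $\alpha_i$ by a step and nothing else. Traversed backwards, it has direction $-e_i$.
- An edge in direction $e_3=-e_3$ changes only $h$. It is present exactly when at least one of the two zones is extreme.

A *skeleton* is a graph $S$ together with a homomorphism to $P$. Its vertices and edges inherit zones and directions from $P$. A direction is *available* at a vertex of $S$ if it occurs at the image of that vertex in $P$. The skeleton is *complete* if every vertex has at least one neighbour in each available direction.

A vertex whose two zones are both extreme is a *corner* and has three available directions. Every other vertex has four. The parity of $h$ plus the two residues shows that $P$, and hence every skeleton, is bipartite.

**Definition 4.2.** A *room* in a skeleton $S$ is a map $\psi:\{0,\dots,a\}\times\{0,\dots,b\}\to V(S)$, with $a,b\ge2$, such that

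- $\psi(i+1,j)$ is an $e_1$-neighbour and $\psi(i,j+1)$ is an $e_2$-neighbour of $\psi(i,j)$, whenever they are defined;
- the first zone of $\psi(i,j)$ is a wall exactly when $i\in\{0,a\}$;
- the second zone of $\psi(i,j)$ is a wall exactly when $j\in\{0,b\}$.

A vertex is *inner* if neither of its zones is a wall, and *marked* if both are marks. Every room has exactly one point $(i,j)$ whose image is marked.

The following lemma is the geometric heart of the construction.

**Lemma 4.3.** Every nonempty, connected, complete planar skeleton $S$ contains a room. One can be found in polynomial time.

*Proof.* Fix a plane embedding. As $S$ is bipartite with minimum degree at least 3, every face has even length at least 4, and a face of length 4 is bounded by a 4-cycle.

Let $\varepsilon(v)\ge0$ be the degree of $v$ minus its number of available directions. Call $v$ *regular* if $\varepsilon(v)=0$. A regular vertex $v$ has a unique neighbour $v+d$ in each available direction $d$. Define the *defect*
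$$\delta=\sum_v\varepsilon(v)+\sum_F(|F|-4).$$
An *anchor* is a vertex with one extreme zone whose other zone is a non-extreme wall. Let $A$ be the number of anchors.

**Step 1: there are many anchors.** Give each vertex the charge $4-\deg v$. A *side edge* is an $e_1$-edge whose second zone is extreme, or an $e_2$-edge whose first zone is extreme. Along its own axis, the zones of the two ends of a side edge lie in exactly one interval $[4(i-1),4i]$ with $i\in[m]$. Send the amount
$$\theta_i=\frac12-\frac{i-1}{m-1}$$
along the edge in the positive direction. Note that $\theta_1=\tfrac12$, $\theta_m=-\tfrac12$ and $|\theta_i|\le\tfrac12$.

A regular corner starts with charge 1 and loses $\tfrac12$ along each of its two side edges. A regular anchor ends with charge $\theta_i-\theta_{i+1}=1/(m-1)$ for some $i$. Every other regular vertex ends with charge 0.

At any vertex, each edge beyond the first in a given direction lowers the initial charge by 1 and brings in at most $\tfrac12$. By (1),
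$$8\le\frac{A}{m-1}-\frac12\sum_v\varepsilon(v)-\sum_F(|F|-4)\le \frac A{m-1}-\frac\delta2 .$$
Hence
$$A>0\qquad\text{and}\qquad\delta<\frac{2A}{m-1}. \tag{2}$$

**Step 2: there are few bad vertices.** A face is *good* if it has length 4 and all its vertices are regular. A vertex is *good* if all faces incident with it are good. Other faces and vertices are *bad*.

A face of length at least 6 satisfies $|F|\le3(|F|-4)$. An irregular vertex satisfies $\deg v\le5\varepsilon(v)$. So the total length of the bad faces is at most
$$3\sum_F(|F|-4)+4\cdot5\sum_v\varepsilon(v)\le20\delta.$$
There are therefore at most $20\delta$ bad vertices. Their degrees sum to at most $4\cdot20\delta+\delta=81\delta$.

**Step 3: directions commute at good vertices.** Let $u$ be good, and let $d\in\{\pm e_1\}$ and $d'\in\{\pm e_2\}$ be available at $u$. We claim that
$$(u+d)+d'=(u+d')+d. \tag{3}$$

Walk around a good face. Because the residues are taken modulo 6, its four directions split into two opposite pairs. Two consecutive directions are not opposite, since the vertex between them would have two neighbours in the same direction. So the directions are $s,s',-s,-s'$, with $s$ and $s'$ on different axes.

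Consequently, edges that are consecutive in the cyclic order at $u$ lie on different axes and span a commuting square. If $u$ is a corner, any two of its three edges are consecutive. Otherwise $u$ has degree 4 and at least one of $-d,-d'$ is available, say $-d$. The edges in directions $d$ and $-d$ are not consecutive, so both are consecutive to the edge in direction $d'$. This proves (3).

**Step 4: exploring from an anchor.** An anchor $v$ lies on one of four *sides*, according to which of its zones is extreme and whether that zone is $0$ or $4m$. Let $d$ be the positive direction along the axis of its non-extreme zone. Let $d'$ be the available direction along the axis of its extreme zone. Both depend only on the side.

Walk from $v$ in direction $d$ until the next wall on that axis. From each vertex of this walk, including its two ends, walk in direction $d'$ until the next wall on that axis. The exploration *fails* if it meets a bad vertex, possibly $v$ itself.

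A walk through good vertices reaches the next wall without repeating a vertex. Otherwise its first repeated vertex, which is not its starting point, would have two distinct neighbours in the backward direction.

Suppose the exploration does not fail. Let $\psi(i,j)$ be the vertex reached by $i$ steps in direction $d$ followed by $j$ steps in direction $d'$. By (3) and induction on $j$, we have $\psi(i+1,j)=\psi(i,j)+d$. A step in direction $d$ preserves the position on the other axis, so all the walks in direction $d'$ have the same length. After transposing or reversing indices if necessary, $\psi$ is a room.

**Step 5: some exploration succeeds.** Suppose that all explorations fail. At most $20\delta$ anchors are bad. For every other anchor, choose a path in its exploration that consists of $d$-steps followed by $d'$-steps and has exactly one bad vertex, at its end. Assign to the anchor the last edge of this path, directed into the bad vertex.

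Given this directed edge and the side, we can retrace the path, because all its earlier vertices are regular. From the tail of the edge, go in direction $-d'$ until the zone on that axis is extreme. Then go in direction $-d$ until the first wall. If we are already on a wall, the anchor is either the current vertex or the vertex on the preceding wall. So there are at most two candidates for each side, and each directed edge is assigned to at most eight anchors.

By Step 2 and (2),
$$A\le20\delta+8\cdot81\delta=668\,\delta<\frac{1336}{1999}\,A,$$
which is a contradiction. Hence some exploration succeeds. All explorations can be carried out in polynomial time. ∎

## 5 Unambiguous computations on planar instances

### 5.1 Tableaux

Let $V$ be an unambiguous verifier. We may assume that $V$ has a single tape, infinite to the right. We write its configurations as rows over an alphabet $\Sigma$, with the state included in the symbol under the head.

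An *initial row* for $x$ consists of a start symbol, the word $x$ over $\{0,1\}$, some word $w$ over $\{0',1'\}$, and any number of blanks. On accepting, $V$ returns to the first cell, which holds the symbol $\mathrm{acc}$ from then on.

We pad finite rows with a symbol $\#\notin\Sigma$ at both ends. There is a function $\Phi$ that computes each symbol of the next row from the three symbols at and beside its position. A head that leaves the row simply disappears.

A *tableau* for $x$ is a rectangular array over $\Sigma$ such that

- the first row is an initial row for $x$;
- each further row is obtained from the preceding one by $\Phi$;
- the last row begins with $\mathrm{acc}$.

The word $w$ in a tableau is the witness of $x$. Hence there is at most one tableau for $x$ with given dimensions, and it can be computed or ruled out with one call to $\mathrm{Search}(V)$. There is a polynomial $T=T(|x|)$ such that $x$ has a $T\times T$ tableau exactly when it has a witness.

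The *tile* at a point of a tableau is the triple $(l,c,r)$ consisting of its symbol $c$ and the symbols to its left and right. Let $\mathcal T=(\Sigma\cup\{\#\})\times\Sigma\times(\Sigma\cup\{\#\})$.

### 5.2 Diagrams

The following intermediate problem separates the part of an instance that has to be planar from the part that does not.

**Definition 5.1.** A *diagram* consists of a planar skeleton $S$, a letter $\ell(u)\in\{0,1,*\}$ for each $u\in V(S)$, and a finite set of variables ranging over $\mathcal T$. The variables include a *tile variable* $t_u$ and a *flood variable* $f_u$ for each $u\in V(S)$. There are three kinds of constraints.

*Equalities.* We require $f_u=f_v$ for each edge $uv$ of $S$. We require $t_u=f_u$ whenever $u$ is marked or is not inner. In addition, the diagram may list arbitrary equalities between variables, called *wires*.

*Restrictions.* The diagram may restrict any variable to a subset of $\mathcal T$.

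*Tile rules.* Let $u$ be inner with $t_u=(l,c,r)$, and let $v$ be a neighbour of $u$ with $t_v=(l',c',r')$.

1. If $v$ is inner and lies in direction $e_1$, then $(c,r)=(l',c')$.
2. If $v$ is inner and lies in direction $e_2$, then $c'=\Phi(l,c,r)$.
3. If $v$ is not inner and lies in direction $-e_1$, then $l=\#$. In direction $e_1$, we require $r=\#$.
4. If $v$ is not inner and lies in direction $-e_2$, then $(l,c,r)$ occurs in some padded initial row. Moreover, $c=\ell(u)$ if $\ell(u)\neq *$, and $c\notin\{0,1\}$ if $\ell(u)=*$.
5. If $v$ is not inner, lies in direction $e_2$, and $l=\#$, then $c=\mathrm{acc}$.

The equalities divide the variables into equivalence classes. The diagram is *valid* if $S$ is complete and every class contains a flood variable. Its *value* is its number of solutions if it is valid, and 0 otherwise.

**Lemma 5.2.** Every diagram has value 0 or 1. The value can be computed in polynomial time with an oracle for $\mathrm{Search}(V)$.

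*Proof.* Validity can be tested directly, so assume that the diagram is valid. In each component of $S$ find a room $\psi$, using Lemma 4.3. Let $x$ be the word formed by the letters other than $*$ on the first inner row of $\psi$.

Whether a padded row is initial depends only on its pairs of consecutive symbols. So in any solution, the tile rules force the variables at the inner points of $\psi$ to be the tiles of a tableau for $x$.

We use the oracle to compute the unique tableau of these dimensions. If there is none, the value is 0. Otherwise we know $t_u$ at the marked vertex $u$ of the room. This determines $f_u$, and hence every flood variable of the component.

After all components have been treated, validity determines every variable. It remains to test whether this one assignment satisfies all constraints. ∎

Call a diagram *sparse* if its skeleton has maximum degree at most 4, its only variables are tile and flood variables, and its wires join tile variables of distinct vertices, with at most two wires at each.

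**Lemma 5.3.** Given $x$ and $T>|x|$, one can construct, in time polynomial in $T$, a valid sparse diagram whose solutions correspond to the $T\times T$ tableaux for $x$. Consequently, $\mathrm{Search}(V)$ reduces to computing the values of sparse diagrams.

*Proof.* Put $n=m(T+1)$. For $(i,j)\in[T]^2$, the *box* $B_{ij}$ consists of two copies of the grid on $\{0,\dots,n\}^2$, with corresponding boundary vertices joined by edges. This graph is planar.

We map $B_{ij}$ to $P$ as follows. The coordinate $h$ names the copy. A grid coordinate $y=q(T+1)+o$, with *offset* $0\le o\le T$, has residue $y\bmod6$. On the first axis its zone is
$$4q\ \text{ if }o=0,\qquad 4q+1\ \text{ if }0<o<i,\qquad 4q+2\ \text{ if }o=i,\qquad 4q+3\ \text{ if }o>i .$$
On the second axis we use $j$ in place of $i$. This makes $B_{ij}$ a complete skeleton. Its marked vertices are those with offsets $(i,j)$.

Let $S$ be the disjoint union of all boxes. A vertex with first offset $o\in\{2,\dots,|x|+1\}$ gets the $(o-1)$-th letter of $x$. All other vertices get $*$. For each $(i,j)\in[T]^2$, join the tile variables of all vertices with offsets $(i,j)$, in all boxes, by a path of wires.

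The class of these tile variables contains the flood variables of $B_{ij}$. The tile variable of a vertex that is not inner equals its own flood variable. So the diagram is valid and has exactly one class for each $(i,j)$. The tile rules say precisely that the values of these classes are the tiles of a tableau for $x$.

For $T=T(|x|)$, the value of the diagram tells us whether $x$ has a witness. Adding a restriction on one tile variable in the first row tests one symbol of the witness. Polynomially many such tests recover it. ∎

### 5.3 From diagrams to planar constraint systems

Two features of diagrams remain to be implemented. The wires need not be planar, and validity is a global condition. We handle the first with crossings, and the second with counters that contribute a factor $k$ when the condition fails.

**Lemma 5.4.** From $V$ and $k$ one can compute a binary constraint language $\Gamma_V$ with the following properties.

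1. From each planar instance $I$ one can compute in polynomial time a diagram whose value is congruent to $Z(I)$ modulo $k$.
2. From each sparse diagram one can compute in polynomial time a planar instance $I$ of maximum degree at most 6 such that $Z(I)$ is congruent to the value of the diagram.

*Proof.* We call the vertices of an instance *sites*. The sort of a site specifies the following data.

- Optionally, a *body*, which is a vertex of $P$ together with a letter. A site with a body has two *registers* $t$ and $f$.
- Up to two further registers, called *wire registers*.
- For each register, a subset of $\mathcal T$ in which its value must lie.

If the body is marked or is not inner, the registers $t$ and $f$ of the site are *tied*. An edge label specifies a set of pairs of registers, one at each end, which are also tied. Tied registers must have equal values. Each edge label is of one of three kinds.

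- An *internal* edge joins sites with the same body, and it ties $t$ to $t$ and $f$ to $f$.
- A *skeleton* edge joins sites whose bodies are adjacent in $P$. It ties $f$ to $f$ and imposes the tile rules on the two registers $t$.
- A *neutral* edge imposes only its ties.

We include all edge labels that fit this description.

Besides its registers, a site holds *counters* with values in $\mathbb Z_k$. Each register has a counter. Tied registers have equal counters, and the counter of every register $f$ is 0.

A site with a body also has one counter for each available direction. These counters are equal across internal edges. A skeleton edge forces, at each of its ends, the counter of the direction in which it leaves that end to be 0.

The domain of a sort consists of all settings of the registers and counters that satisfy the conditions at the site itself. This defines a finite language.

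(1) Given $I$, delete the neutral edges and the sites without a body, contract the internal edges, and merge parallel edges. The result is a skeleton $S$. It is planar because it is a minor of $I$.

The registers $t$ and $f$ of each contracted set give its tile and flood variables. The wire registers give further variables. The remaining ties give wires, and the subsets give restrictions. We thus obtain a diagram whose solutions correspond to the valid settings of the registers.

The counters are constrained independently of the registers. They have $k^e$ settings, where $e$ is the sum of two numbers:

- the number of classes of variables that contain no flood variable;
- the number of pairs consisting of a vertex of $S$ and an available direction in which it has no neighbour.

Thus $e=0$ exactly when the diagram is valid. In either case $Z(I)$ is congruent to its value.

(2) Take a straight-line plane drawing of the skeleton. Draw each wire as two line segments through a point in general position. There are polynomially many crossings, and each involves only two curves.

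Each skeleton vertex becomes a site with the corresponding body and restrictions. For each skeleton edge $uv$, choose one end $u$. Every crossing on this edge becomes a site with the body of $u$ and one wire register. The pieces of the edge become internal edges, except that the piece ending at $v$ becomes a skeleton edge. Every crossing of two wires becomes a site with no body and two wire registers.

Along each wire, join consecutive sites by a path of two neutral edges, through a new site with one wire register. These edges tie together the registers that carry the wire, starting and ending at registers $t$.

The result is a simple planar instance of maximum degree at most 6. Part (1) turns it back into the given diagram, apart from extra variables that are each equated with a tile variable. These do not change the value. ∎

## 6 Problems of intermediate complexity

We can now assemble the main theorem.

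**Theorem 1.2.** *Let $k\ge2$ and let $V$ be an unambiguous verifier. There is a simple graph $H$ such that $\#_k\mathrm{PlanarHomsTo}H$ and $\mathrm{Search}(V)$ are equivalent under polynomial-time Turing reductions.*

*Proof.* Apply Theorem 1.5 to $\Gamma_V$ with $\Delta=6$, and let $H$ be the resulting graph.

By Theorem 1.5(1), Lemma 5.4(1) and Lemma 5.2, the problem $\#_k\mathrm{PlanarHomsTo}H$ reduces to $\mathrm{Search}(V)$.

Conversely, the value of a diagram is 0 or 1, so it is determined by its residue modulo $k$. Lemma 5.3, Lemma 5.4(2) and Theorem 1.5(2) therefore reduce $\mathrm{Search}(V)$ to $\#_k\mathrm{PlanarHomsTo}H$. ∎

*Proof of Corollary 1.3.* (1) Primality is decidable in polynomial time [1]. So there is an unambiguous verifier that accepts, for each positive integer, a canonical encoding of the sorted list of its prime factors. Apply Theorem 1.2.

(2) Choose $V$ such that $F=\mathrm{Search}(V)$ is not in $\mathsf{FP}$. We use Ladner's delayed diagonalisation [13], which we recall because we need it for search problems.

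For a polynomial-time computable function $g$ of the input length, given in unary, let $F_g(x)=F(x)$ if $g(|x|)$ is even, and $F_g(x)=\text{“none”}$ otherwise. Then $F_g$ is again the search problem of an unambiguous verifier.

Enumerate the clocked polynomial-time oracle machines as $M_0,M_1,\dots$. Requirement $2i$ says that $M_i$ with a trivial oracle does not compute $F_g$. Requirement $2i+1$ says that $M_i$ with oracle $F_g$ does not compute $F$.

Put $g(0)=0$. To compute $g(n)$, first spend $n$ steps recomputing $g(0),g(1),\dots$ on lengths less than $n$, and let $j$ be the last value obtained. Then spend $n$ steps on an exhaustive search, using only these values of $g$, for an input that witnesses requirement $j$. Put $g(n)=j+1$ if one is found, and $g(n)=j$ otherwise.

The function $g$ is nondecreasing. Suppose it were eventually constant with value $j$. Then requirement $j$ would fail. For even $j$, the function $F_g$ would be in $\mathsf{FP}$ and would agree with $F$ on all but finitely many inputs. For odd $j$, the function $F$ would reduce to $F_g$, which would be trivial on all but finitely many inputs. Both cases give $F\in\mathsf{FP}$, a contradiction.

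So all requirements hold: $F_g\notin\mathsf{FP}$, and $F$ does not reduce to $F_g$. On the other hand, $F$ reduces to every $\#_k\mathsf P$-hard problem, because the number of witnesses with a given prefix is 0 or 1 and is therefore determined modulo $k$. Hence $F_g$ is not $\#_k\mathsf P$-hard. Apply Theorem 1.2 to $F_g$. ∎

When $k$ is prime, the theorem of Bulatov and Kazeminia [2] implies that the graph of Corollary 1.3(2) gives a $\#_k\mathsf P$-complete problem on unrestricted inputs. For this target, planarity lowers the complexity without making the problem tractable.

## 7 Undecidability

The same construction lets a halting computation switch on a hard problem.

**Theorem 1.4.** *Let $k\ge2$. From a Turing machine $M$ one can compute a simple graph $H_M$ such that $\#_k\mathrm{PlanarHomsTo}H_M$ is $\#_k\mathsf P$-complete if $M$ halts on the empty input, and is in $\mathsf{FP}$ otherwise.*

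*Proof.* Let $V_M$ reject unless $x$ and $w$ are both empty. In that case it simulates $M$ on the empty input and accepts if $M$ halts. This machine need not halt. However, the definitions of tableaux and diagrams, the construction in Lemma 5.3, and Lemma 5.4 use only its transition rule. A tableau for $V_M$ exists exactly when $M$ halts.

Let $\Gamma_0$ be the language with one sort for each subset of $\{0,1\}^j$, for $j\in[3]$. Its edge labels equate one coordinate of the tail with one coordinate of the head.

Counting the satisfying assignments of a 3-CNF formula is $\#_k\mathsf P$-complete modulo $k$, since the standard reductions are parsimonious. This problem reduces parsimoniously to planar instances of $\Gamma_0$ of maximum degree at most 4, as follows.

- Represent each clause by a site whose domain is its set of satisfying assignments.
- Represent each variable by a path of equal copies, one for each occurrence and at least one in total.
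- Draw the resulting graph in the plane, and replace each crossing by a site with domain $\{0,1\}^2$ that passes on both bits. Subdivide edges by sites with domain $\{0,1\}$ to keep the graph simple.

Let $\Gamma$ be the disjoint union of $\Gamma_{V_M}$ and $\Gamma_0$, together with edge labels that join a sort of one to a sort of the other and impose no constraint. Give every sort one additional counter in $\mathbb Z_k$. This counter must be equal across every edge, and it must be 0 at every site with a body.

For an instance $I$ of $\Gamma$, let $I_1$ and $I_0$ be its parts over $\Gamma_{V_M}$ and $\Gamma_0$, without the additional counter. Let $e$ be the number of components of $I$ that contain no site with a body. Then
$$Z(I)=k^{e}\,Z(I_1)\,Z(I_0). \tag{4}$$
Let $H_M$ be the graph given by Theorem 1.5 for $\Gamma$ and $\Delta=7$.

Suppose that $M$ does not halt, and let $I$ be a nonempty planar instance. If no site has a body, then $e\ge1$. Otherwise the diagram of $I_1$ has a nonempty skeleton. If this diagram is valid, it contains a room by Lemma 4.3. A solution would put a tableau on that room, so the diagram has value 0. In all cases (4) gives $Z(I)\equiv0\pmod k$. By Theorem 1.5(1), the problem $\#_k\mathrm{PlanarHomsTo}H_M$ is in $\mathsf{FP}$.

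Suppose that $M$ halts. Lemmas 5.3 and 5.4 give a fixed planar instance $I^*$ of $\Gamma_{V_M}$, of maximum degree at most 6, with $Z(I^*)\equiv1\pmod k$. Every component of $I^*$ contains a site with a body.

Given a planar instance $I_0$ of $\Gamma_0$ of maximum degree at most 4, join each of its components to a separate copy of $I^*$ by one unconstrained edge. The resulting instance $I$ is planar, has maximum degree at most 7, and has $e=0$. By (4), $Z(I)\equiv Z(I_0)\pmod k$. Theorem 1.5(2) now shows that $\#_k\mathrm{PlanarHomsTo}H_M$ is $\#_k\mathsf P$-hard. It belongs to $\#_k\mathsf P$ by definition. ∎

## References

[1] M. Agrawal, N. Kayal and N. Saxena. PRIMES is in P. *Annals of Mathematics* 160, 2004.

[2] A. A. Bulatov and A. Kazeminia. Complexity classification of counting graph homomorphisms modulo a prime number. *STOC 2022*, 1024–1037.

[3] J.-Y. Cai, A. Maran and B. Young. Planar graph homomorphisms: a dichotomy and a barrier from quantum groups. arXiv:2601.23198, 2026.

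[4] J.-Y. Cai and Z. Tang. Entrywise logarithmic matrix algebra and dichotomy of planar graph homomorphisms. arXiv:2610.00828, 2026.

[5] M. Dyer and C. Greenhill. The complexity of counting graph homomorphisms. *Random Structures & Algorithms* 17, 2000.

[6] J. Faben and M. Jerrum. The complexity of parity graph homomorphism: an initial investigation. *Theory of Computing* 11, 2015.

[7] J. Focke, L. A. Goldberg, M. Roth and S. Živný. Counting homomorphisms to $K_4$-minor-free graphs, modulo 2. arXiv:2006.16632, 2020.

[8] A. Göbel, L. A. Goldberg and D. Richerby. Counting homomorphisms to square-free graphs, modulo 2. arXiv:1501.07539, 2015.

[9] A. Göbel, J. A. G. Lagodzinski and K. Seidel. Counting homomorphisms to trees modulo a prime. arXiv:1802.06103, 2018.

[10] J. Grollmann and A. L. Selman. Complexity measures for public-key cryptosystems. *SIAM Journal on Computing* 17, 1988.

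[11] P. Hell and J. Nešetřil. On the complexity of $H$-coloring. *Journal of Combinatorial Theory, Series B* 48, 1990.

[12] A. Kazeminia and A. A. Bulatov. Counting homomorphisms modulo a prime number. arXiv:1905.10682, 2019.

[13] R. E. Ladner. On the structure of polynomial time reducibility. *Journal of the ACM* 22, 1975.

[14] C. Liu and B. Meng. A dichotomy for planar graph homomorphisms with nonnegative weights. arXiv:2610.05412, 2026.

[15] M. V. Sapir, J.-C. Birget and E. Rips. Isoperimetric and isodiametric functions of groups. *Annals of Mathematics* 156, 2002.

[16] L. G. Valiant. Accidental algorithms. *FOCS 2006*.

[17] Tractability of planar counting problems is undecidable on small domains. arXiv:2612.20631, 2026.
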